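\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Aff}{\mathbb A}
\newcommand{\pD}{{}^{\mathrm p}\!D}
\newcommand{\pH}{{}^{\mathrm p}\mathcal H}
\newcommand{\Ex}{\mathbb E}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\pr}{pr}

\title[Fixed-key statistics of algebraic block ciphers]{Fixed-Key Statistics of Algebraic Block Ciphers: Key Schedules, Perverse Sheaves, and the Daemen--Rijmen Distributions}
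\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11T23, 94A60; Secondary 14F20, 60F05}
\keywords{Block ciphers, key schedules, MiMC, exponential sums, perverse sheaves, weights, limit distributions}

\begin{document}

\begin{abstract}
It is a standard assumption in cryptanalysis that, as the key of a block cipher varies, each linear correlation is normally distributed and each differential count has a Poisson distribution. We prove this for key-alternating ciphers on $\mathbb F_q^w$ whose S-box is a power map, or inversion if $w\ge2$, and whose mixing matrices have no zero entry. The key is a single block and the round keys are arbitrary bijective functions of it; MiMC is an example. For almost all round constants, both laws hold for all nonzero masks and differences at once, as $q$ and the number of rounds tend to infinity at any relative rate. With logarithmically many rounds, every key satisfies the linear and differential bounds of a random permutation, up to constant factors. These results follow from an explicit estimate for the joint law of $t$ ciphertexts under arbitrary keys, which gains a factor $q^{-1/2}$ every two rounds. The proof shows that two rounds lower the perverse degree of a complex, modulo constant sheaves.
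\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Fq$ be a finite field of characteristic $p$ with a nontrivial additive character $\psi$, let $w\ge1$, and put $N=q^w$. The resistance of a permutation $\sigma$ of $\Fq^w$ to linear and differential cryptanalysis is measured by the numbers
\begin{align*}
W_\sigma(a,b)&=N^{-1/2}\sum_{x\in\Fq^w}\psi\big(\langle b,\sigma(x)\rangle-\langle a,x\rangle\big),\\
D_\sigma(a,b)&=\lambda\cdot\#\{x\in\Fq^w:\sigma(x+a)-\sigma(x)=b\},
\end{align*}
for nonzero $a,b\in\Fq^w$. Here $\lambda=\frac12$ if $p=2$ and $\lambda=1$ otherwise, so that $D_\sigma(a,b)$ counts the unordered \emph{right pairs} $\{x,x+a\}$. Let $G$ be a standard real Gaussian variable if $p=2$, and a rotation-invariant complex Gaussian variable with $\Ex|G|^2=1$ otherwise. For a uniformly random $\sigma$ and large $N$, the law of $W_\sigma(a,b)$ is close to that of $G$, and the law of $D_\sigma(a,b)$ is close to the Poisson law of mean $\lambda$.

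A block cipher is a small and highly structured family of permutations, indexed by keys. Following Daemen and Rijmen \cite{DR}, one commonly assumes that the same two laws describe its behaviour as the key varies. The problem is to prove this for a concrete round function and an actual key schedule; see \cite{AABL,KLW}. We do so for the following ciphers.

The S-box $s\colon\Fq\to\Fq$ is of one of two types:
\begin{itemize}
\item[(Pow)] $s(x)=x^d$, where $d\ge3$ and $\gcd(d,p(q-1))=1$;
\item[(Inv)] $s(x)=x^{-1}$ with $s(0)=0$. In this case we assume $w\ge2$, and put $d=3$ in all estimates.
\end{itemize}
Let $S$ apply $s$ to each coordinate. Let $r\ge2$, and let $M_1,\dots,M_r\in\GL_w(\Fq)$ be matrices without zero entries, for instance MDS matrices. The \emph{key schedule} is an arbitrary sequence of bijections $\kappa_0,\dots,\kappa_r$ of $\Fq^w$. Given \emph{round constants} $c=(c_0,\dots,c_r)\in(\Fq^w)^{r+1}$ and a key $k\in\Fq^w$, define $E_{c,k}(x)=z_r$ by
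\begin{equation}\label{eq:cipher}
z_0=x+\kappa_0(k)+c_0,\qquad z_j=M_jS(z_{j-1})+\kappa_j(k)+c_j\quad(1\le j\le r).
\end{equation}
The cipher MiMC \cite{MiMC} has $w=1$, $s(x)=x^3$, $M_j=1$, $\kappa_j(k)=k$ and $r=\lceil\log_3q\rceil$. Its constants are drawn at random once and then published. We write $W_k$ and $D_k$ for $W_\sigma$ and $D_\sigma$ with $\sigma=E_{c,k}$, and $\Pr_k$ and $\Pr_c$ for probabilities over a uniform key and over uniform constants.

\begin{mainthm}\label{thmA}
Let $\varepsilon,\nu>0$. There is $r_0=r_0(d,w,\varepsilon,\nu)$ such that, if $\min(q,r)\ge r_0$, then all but a proportion $N^{-\nu}$ of the constants $c$ have the following properties for all nonzero $a,b\in\Fq^w$.
\begin{enumerate}[(i)]
\item For every closed convex set $R\subseteq\mathbb C$,
\[
\big|{\Pr}_k\big(W_k(a,b)\in R\big)-\Pr(G\in R)\big|\le\varepsilon .
\]
\item $\displaystyle\sum_{m\ge0}\Big|{\Pr}_k\big(D_k(a,b)=m\big)-e^{-\lambda}\frac{\lambda^m}{m!}\Big|\le\varepsilon$.
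\end{enumerate}
\end{mainthm}

In (i) and (ii) the constants are fixed and only the key varies. No relation between $q$ and $r$ is required. The second theorem excludes weak keys.

\begin{mainthm}\label{thmB}
Let $\theta,\nu>0$. There is $C=C(d,w,\theta,\nu)$ such that, if $q\ge C$ and $r\ge\theta\log q$, then all but a proportion $N^{-\nu}$ of the constants $c$ satisfy
\[
|W_k(a,b)|\le C\sqrt{\log N},\qquad D_k(a,b)\le C\,\frac{\log N}{\log\log N}
\]
for every key $k$ and all nonzero $a,b\in\Fq^w$.
\end{mainthm}

Both theorems apply to MiMC with its specified number of rounds. Its specification takes $c_0=c_r=0$, but this makes no difference: changing $c_0$ and $c_r$ preserves $D_k(a,b)$ and multiplies $W_k(a,b)$ by a $p$-th root of unity independent of $k$.

The two theorems come from a comparison with the \emph{ideal cipher}, a family $(\sigma_k)_{k\in\Fq^w}$ of independent uniform permutations. We mark probabilities and expectations in this model by the subscript $\id$.

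\begin{mainthm}\label{thmC}
Let $t\ge1$ and $k_i,x_i,y_i\in\Fq^w$ for $1\le i\le t$. Suppose that the pairs $(k_i,x_i)$ are distinct, and that the pairs $(k_i,y_i)$ are distinct. Then
\[
\Big|{\Pr}_c\big(E_{c,k_i}(x_i)=y_i\text{ for all }i\big)-{\Pr}_{\id}\big(\sigma_{k_i}(x_i)=y_i\text{ for all }i\big)\Big|\le\Big(\frac{(d+2)^{10tw}}{\sqrt q}\Big)^{\lfloor r/2\rfloor}.
\]
In case \textup{(Pow)} the numerator $(d+2)^{10tw}$ may be replaced by $12(d+2)^{(4t+2)w}$.
\end{mainthm}

For example, for the MiMC parameters $q=2^{129}$ and $r=82$, the bound for $t=4$ is less than $2^{-783}$. Over random $c$, any four ciphertexts, under any keys, are thus within statistical distance $2^{-267}$ of those of the ideal cipher.

Some restrictions are unavoidable. In case (Pow) with $w=1$, Weil's bound gives $|W_k(a,b)|<d^r$, so $r$ must tend to infinity for the limit to be Gaussian. For inversion with $w=1$, the permutation $E_{c,k}$ agrees with a M\"obius transformation outside at most $r$ points, and cross-ratios show that Theorem~\ref{thmC} would fail for $t=4$. Other restrictions belong to the method. It needs a large field, so it gives nothing for AES. It also does not certify any particular list of constants.

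Theorem~\ref{thmC} is proved in Section~\ref{sec:law}, and Theorems~\ref{thmA} and~\ref{thmB} in Section~\ref{sec:moments}.

\subsection*{On the proofs}
Arrange the states of $t$ encryptions as the rows of a matrix. A round applies $s$ to every entry, applies an affine map depending on the keys, and adds the same random vector to all rows. The law of the matrix is the trace function of an $\ell$-adic complex of weights $\le0$, and the last step is an averaging functor. Averaging does not raise the perverse degree. A simple constituent can remain in the top degree only if it is already invariant under adding a common vector to the rows.

We show that the constant sheaf is the only one that stays invariant through two rounds. For a power map, Kummer theory forces such a sheaf to be preserved by independent roots of unity in the different coordinates. For inversion, M\"obius transformations and the mixing matrix generate a large group of birational symmetries. In each case, conjugating the given translations by the new symmetries produces translations in every direction.

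Constant sheaves contribute only to the main term, so we can discard the top perverse degree after every second round. By Deligne's theorem each lost degree is worth a factor $q^{-1/2}$. A recursion shows that the Betti numbers of the truncated complexes grow only exponentially in $twr$. This allows $t$ to be of order $\log q$, as Theorem~\ref{thmB} requires.

\subsection*{Logical structure}
The geometric core is Theorem~\ref{thm:rigid}. Theorem~\ref{thmC} follows from it and from the standard facts (F1)--(F5) below. Theorems~\ref{thmA} and~\ref{thmB} use only Theorem~\ref{thmC}, the method of moments, and classical properties of random permutations (Lemma~\ref{lem:random}). It is essential for Theorem~\ref{thmA} that Theorem~\ref{thmC} allows several different keys, since this is what makes averages over the keys concentrate as functions of $c$.

\subsection*{Relation to other work}
The gap between averages over independent round keys and the behaviour of a fixed key was made explicit by Lai, Massey and Murphy in their hypothesis of stochastic equivalence \cite{LMM}. Daemen and Rijmen \cite{DR} derived the normal and Poisson laws for random permutations, and argued for such laws for key-alternating ciphers under further assumptions. Abdelraheem, \AA gren, Beelen and Leander \cite{AABL} gave examples where the usual assumptions fail, one of them a two-round cipher built from $x^3$. The closest positive result known to us is that of Kranz, Leander and Wiemer \cite{KLW}, whose model of random round constants we adopt. They showed that for a linear key schedule the variance of a correlation, averaged over the constants, is the same as for independent round keys. For the ciphers \eqref{eq:cipher}, Theorem~\ref{thmA} gives the whole limiting distribution, for almost every individual choice of constants, and without linearity of the schedule.

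When all the $k_i$ are equal, Theorem~\ref{thmC} concerns $t$-wise independence with independent round keys. In that setting, Liu, Tessaro and Vaikuntanathan \cite{LTV} proved almost pairwise independence for concrete S-boxes, and Liu, Pelecanos, Tessaro and Vaikuntanathan \cite{LPTV} treated larger $t$ for secret random S-boxes. We borrow the term ``layout'' from \cite{LPTV}. Correlated round keys have been analysed when the round functions are themselves random permutations; see Tessaro and Zhang \cite{TZ}.

Beyne and Bouvier \cite{BB} used $\ell$-adic cohomology to bound fixed-key correlations of constructions of low degree. Bounds in terms of the degree are trivial for full MiMC, where $3^r\ge q$. The general principle of deducing cancellation from perversity and weights is that of Katz and Laumon \cite{KL} and of Fouvry and Katz \cite{FK}.

\subsection*{Organization}
Section~\ref{sec:prelim} contains the background on sheaves and on random permutations. Section~\ref{sec:rigid} classifies the sheaves that stay invariant through two rounds. Section~\ref{sec:law} turns this classification into an estimate, and Section~\ref{sec:moments} draws the statistical conclusions.

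\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Conventions}
Let $\Omega$ be an algebraic closure of $\Fq$. Fix a prime $\ell\ne p$ and an identification of $\Ql$ with $\mathbb C$. A complex is an object of $D^b_c(X,\Ql)$, where $X$ is separated and of finite type over $\Fq$ or $\Omega$; over $\Fq$ all our complexes are mixed. Functors are derived. The trace function of a complex $K$ over $\Fq$ is written $t_K$. A \emph{constituent} of a perverse sheaf is a Jordan--H\"older factor over $\Omega$. We rely on the following results.

\begin{itemize}
\item[(F1)] $K\in\pD^{\le m}$ if and only if $\dim\operatorname{supp}\mathcal H^i(K)\le m-i$ for all $i$; in that case $\mathcal H^i(K)=0$ for $i>m$. If the fibres of $f$ have dimension at most $e$, then $f_!$ and $f^*$ send $\pD^{\le m}$ into $\pD^{\le m+e}$. Direct image by a finite morphism is t-exact and commutes with intermediate extension \cite[4.0, 4.1.3, 4.2.4]{BBD}.
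\item[(F2)] Perverse sheaves have finite length. A simple perverse sheaf $L$ over $\Omega$ has irreducible support $V$, and is determined by $V$ and by the irreducible representation $\rho$ of the absolute Galois group of $\Omega(V)$ on its generic stalk. We write $L=(V,\rho)$. The restriction of $L$ to an open set meeting $V$ is simple, and $L$ is its intermediate extension \cite[4.3.1]{BBD}.
\item[(F3)] For a projection $f\colon\Aff^e\times X\to X$, the functor $f^*[e]$ is t-exact, preserves simple perverse sheaves and commutes with intermediate extension \cite[4.2.4--4.2.6]{BBD}. Also $f^!=f^*[2e](e)$, and $f_!f^!\to\id$ is an isomorphism, so $f^!$ is fully faithful.
\item[(F4)] Complexes of weights $\le0$ are preserved by $f^*$, by $f_!$, by $[2e](e)$ and by perverse truncation \cite[3.3.1]{Deligne}, \cite[5.1.14, 5.4.1]{BBD}. For such a complex $K$, the eigenvalues of Frobenius on $\mathcal H^i(K)$ at an $\Fq$-point have absolute value at most $q^{i/2}$.
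\item[(F5)] If $X\subseteq\Aff^m_\Omega$ is defined by $e$ equations of degree at most $d$, then
\[
\sum_i\dim H^i_c(X,\Ql)\le3(d+2)^{m+e}.
\]
This is \cite[Th.~12]{Katz} with trivial characters; see \cite{WZ} for refinements.
\end{itemize}

\subsection{Invariant complexes}
Fix $t\ge1$ and put $n=tw$. Let $Y\cong\Aff^n$ be the space of $t\times w$ matrices $x=(x_{il})$. We regard the rows $x_1,\dots,x_t$ as vectors, on which $\GL_w$ acts simultaneously. The group $T=\mathbb G_a^w$ acts on $Y$ by adding the same vector to every row. The first row gives an isomorphism $Y\cong T\times Y/T$, so (F3) applies to the quotient map $\pi$.

A complex on a $T$-stable open set $U\subseteq Y$ is \emph{invariant} if it is pulled back from $U/T$. By (F3), the perverse truncations of an invariant complex are invariant. So are the constituents of its perverse cohomology sheaves, and their intermediate extensions to $Y$. Define
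\[
\Av K=\pi^!\pi_!K=\pi^*\pi_!K[2w](w).
\]
This complex is invariant. Over $\Fq$, its trace function is the average of $t_K$ under $T(\Fq)$.

\begin{lemma}\label{lem:av}
If $K\in\pD^{\le0}(U)$, then $\Av K\in\pD^{\le0}(U)$, and over $\Omega$ the perverse sheaf $\pH^0(\Av K)$ is a quotient of $\pH^0(K)$.
\end{lemma}

\begin{proof}
The first assertion follows from (F1). Suppose that the adjunction map $K\to\Av K$ is not surjective on $\pH^0$, and let $L$ be a simple quotient of the cokernel. There is then a nonzero map $\Av K\to L$ whose composite with $K\to\Av K$ is zero. But $L$ is invariant, say $L=\pi^!L'$. As $\pi^!$ is fully faithful, composition with the adjunction map is a bijection
\[
\operatorname{Hom}(\pi^!\pi_!K,\pi^!L')=\operatorname{Hom}(\pi_!K,L')=\operatorname{Hom}(K,\pi^!L').
\]
This is a contradiction.
\end{proof}

Let $B$ be a variety over $\Omega$ and $v\colon B\to\Aff^m$ a morphism. We call a complex $L$ on $\Aff^m\times B$ \emph{constant along $v$} if $\phi^*L\cong L$ for every map of the form
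\[
\phi(x,y)=\big(x+f(x,y)v(y),\,y\big),
\]
where $f$ is a regular function. The map $\phi$ need not be invertible. An invariant complex is constant along the directions of $T$, because $\pi\phi=\pi$ for the corresponding maps $\phi$.

\begin{lemma}\label{lem:directions}
Let $L$ be a complex on $\Aff^m\times B$.
\begin{enumerate}[(i)]
\item Let $g\colon B\to\GL_m$ be a morphism, viewed as an automorphism of $\Aff^m\times B$. If $g^*L\cong L$ and $L$ is constant along $v$, then $L$ is constant along $gv$.
\item If $L$ is constant along $v_1,\dots,v_m$, and these form a basis at every point of $B$, then $L$ is pulled back from $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $\phi$ has the above form for $gv$, then $g^{-1}\phi g$ has that form for $v$.

(ii) Let $\phi_i$ set to zero the $i$-th coordinate in the basis $v_1,\dots,v_m$. Then $\phi_i^*L\cong L$, and $\phi_1\cdots\phi_m$ is the map $(x,y)\mapsto(0,y)$.
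\end{proof}

\subsection{Random permutations}
The next lemma is classical; compare \cite{DR}. We include a proof to have the required uniformity.

\begin{lemma}\label{lem:random}
Let $\sigma$ be a uniform permutation of $\Fq^w$, let $a,b\ne0$, and put $W=W_\sigma(a,b)$ and $D=D_\sigma(a,b)$. Let $X_m$ be the number of sets of $m$ pairwise disjoint right pairs.
\begin{enumerate}[(i)]
\item $\Ex|W|^{2h}\le(C_0h)^h$ for all integers $h\ge1$, with an absolute constant $C_0\ge1$.
\item $\Ex X_m\le4^m/m!$ if $4m\le N$.
\item For fixed $i,j$, as $N\to\infty$, the difference $\Ex W^i\overline W{}^j-\Ex G^i\overline G{}^j$ tends to zero. So does the difference between $\Ex D^i$ and the $i$-th moment of the Poisson law of mean $\lambda$. The convergence is uniform in $p,\psi,a,b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $W=N^{-1/2}\sum_xf(x)g(\sigma(x))$, where $f$ and $g$ are nontrivial characters of $\Fq^w$. Then $\Ex W=0$, and composing $\sigma$ with a transposition changes $W$ by at most $4N^{-1/2}$. Reveal the values of $\sigma$ one at a time. Azuma's inequality gives $\Pr(|\operatorname{Re}W|\ge u)\le2e^{-u^2/32}$, and likewise for $\operatorname{Im}W$. This proves (i).

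Let $|\omega|=1$, with $\omega=1$ if $p=2$. The real matrix $N^{-1/2}\operatorname{Re}(\omega f(x)g(y))$ has zero row and column sums and entries of size at most $N^{-1/2}$. The sum of the squares of its entries is $N$ if $p=2$, and $N/2$ otherwise. By the combinatorial central limit theorem \cite{Bolthausen}, the distribution function of $\operatorname{Re}(\omega W)$ is within $O(N^{-1/2})$ of that of a centred Gaussian of variance $1$, respectively $\frac12$. The Cram\'er--Wold theorem and (i) give the assertion about $W$ in (iii).

The $\lambda N$ pairs $\{x,x+a\}$ are the edges of a graph of maximum degree at most two. A given set of $m$ disjoint edges consists of right pairs with probability at most $N^m/(N-2m)^{2m}$, and there are at most $N^m/m!$ such sets. This proves (ii). For fixed $m$, the probability is $(1+O_m(N^{-1}))N^{-m}$, and the number of sets is $(1+O_m(N^{-1}))(\lambda N)^m/m!$.

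Now consider sets of $m$ edges that are not pairwise disjoint, with $v$ vertices and $e$ connected components, so that $v\ge2e+1$. There are $O_m(N^e)$ of them. Each consists of right pairs with probability $O_m(N^{e-v})$, since one value of $\sigma$ then determines all its values on a component. Hence $\Ex\binom Dm=\lambda^m/m!+O_m(N^{-1})$, which completes (iii).
\end{proof}

\section{The rigidity of two rounds}\label{sec:rigid}

In this section we work over $\Omega$. Let $Y^\times\subset Y$ be the torus of matrices without zero entries; every nonempty $T$-stable subset of $Y$ meets it. Applying $x^d$ in case (Pow), or $x^{-1}$ in case (Inv), to each entry defines a finite \'etale morphism $S\colon Y^\times\to Y^\times$. For simple \emph{invariant} perverse sheaves $L,L'$ on $Y$, write
\[
L\rightsquigarrow L'\quad\text{if}\quad L'|_{Y^\times}\text{ is a constituent of }S_*(L|_{Y^\times}).
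\]
Let $M\in\GL_w(\Omega)$ have no zero entry, and let $\delta\in Y(\Omega)$. Define
\[
A(x)_i=Mx_i+\delta_i,\qquad U_\delta=\{x\in Y:\text{the pairs }(\delta_i,x_i)\text{ are distinct}\}.
\]
The automorphism $A$ preserves $U_\delta$. It normalizes $T$, so $A_*$ and $A^*$ preserve invariance.

\begin{theorem}\label{thm:rigid}
Let $L_0,L_1,L_2$ be simple invariant perverse sheaves on $Y$ with $L_0\rightsquigarrow L_1$ and $A_*L_1\rightsquigarrow L_2$. If the support of $L_1$ meets $U_\delta$, then $L_2$ is the constant perverse sheaf $\Ql[n]$ on $Y$.
\end{theorem}

\subsection{Power maps}
A \emph{layout} is a linear subspace of $Y$ defined by a set of equations $x_{il}=x_{i'l}$, each comparing two entries of one column. A layout is $T$-stable, and is a product of subspaces of the $w$ column spaces.

\begin{lemma}\label{lem:kummer}
In case \textup{(Pow)}, if $L\rightsquigarrow L'$, then there is a layout $\Lambda$ such that $L$ and $L'$ are both the constant perverse sheaf of rank one on $\Lambda$.
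\end{lemma}

\begin{proof}
Write $L=(V,\rho)$ and $L'=(V',\rho')$. By (F1), $S_*(L|_{Y^\times})$ is the intermediate extension of the representation induced by $\rho$. Induction from a subgroup of finite index preserves semisimplicity in characteristic zero. Hence $V'$ is the closure of $S(V\cap Y^\times)$, and by Frobenius reciprocity $\rho$ is a constituent of the restriction of $\rho'$ to the Galois group of $\Omega(V)$.

Let $\Lambda$ be the smallest layout containing $V$. Choose coordinates $\xi_1,\dots,\xi_m$ on $\Lambda$ by taking one entry from each class of entries identified by $\Lambda$. Then $\Omega(V)$ is generated by the $\xi_\alpha$, and its subfield $\Omega(V')$ by the $\xi_\alpha^d$. Suppose that $\xi_\alpha$ and $\xi_\beta$ lie in the same column and $\xi_\alpha^d=\xi_\beta^d$ on $V$. As $V$ is $T$-stable, $(\xi_\alpha+u)^d=(\xi_\beta+u)^d$ on $V$ for all $u\in\Omega$. The coefficient of $u^{d-1}$ gives $\xi_\alpha=\xi_\beta$ on $V$, because $p\nmid d$. So $\alpha=\beta$, by the minimality of $\Lambda$.

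Since $V'\cong T\times V'/T$, we may write $\Omega(V')=F(u_1,\dots,u_w)$, where $F=\Omega(V'/T)$ and the $u_l$ are the entries of the first row. If $\xi_\alpha$ lies in column $l$, then
\[
\xi_\alpha^d=u_l+e_\alpha\qquad\text{with }e_\alpha\in F.
\]
By the previous paragraph, these $m$ elements are pairwise non-associate primes of the polynomial ring $F^{\mathrm{sep}}[u_1,\dots,u_w]$. By Kummer theory, adjoining their $d$-th roots to $F^{\mathrm{sep}}(u)$ gives an extension of degree $d^m$. This has two consequences.

First, $\Omega(V)/\Omega(V')$ is Galois with group $\mu_d^m$, acting by $\xi_\alpha\mapsto\zeta_\alpha\xi_\alpha$. Thus the diagonal group $\mu_d^m\subset\GL(\Lambda)$ preserves $V$. Second, $\Omega(V)$ is linearly disjoint from $F^{\mathrm{sep}}(u)$ over $F(u)$. Since $L'$ is invariant, $\rho'$ factors through $\Gal(F^{\mathrm{sep}}(u)/F(u))$. Its restriction to the Galois group of $\Omega(V)$ therefore has the same image. So this restriction is irreducible and equals $\rho$. By (F2), $\zeta^*L\cong L$ on $\Lambda$ for every $\zeta\in\mu_d^m$.

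Let $\mathbf 1_l\in\Lambda$ have entries $1$ in column $l$ and $0$ elsewhere. The complex $L$ on $\Lambda$ is constant along $\mathbf 1_l$, hence along all $\zeta\mathbf 1_l$ by Lemma~\ref{lem:directions}(i). These vectors span $\Lambda$: if $\zeta$ is nontrivial only at a coordinate $\alpha$ in column $l$, then $\zeta\mathbf 1_l-\mathbf 1_l$ spans the $\alpha$-th coordinate axis. By Lemma~\ref{lem:directions}(ii), with $B$ a point, $L$ is constant on $\Lambda$. Hence $V=V'=\Lambda$ and $\rho$ is trivial of rank one. So is $\rho'$, which has the same image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid} in case \textup{(Pow)}]
By Lemma~\ref{lem:kummer}, $L_1$ is constant on a layout $\Lambda$, and $A_*L_1\cong L_2$ is constant on a layout $\Lambda'=A(\Lambda)$. Both are linear subspaces, so $\delta=A(0)\in\Lambda'$ and $\Lambda'=M\Lambda$.

Suppose that an equation $x_{il}=x_{i'l}$ with $i\ne i'$ holds on $\Lambda'$. Then
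\[
\sum_{m=1}^wM_{lm}(x_{im}-x_{i'm})=0\quad\text{on }\Lambda .
\]
As $\Lambda$ is a product over the columns and every $M_{lm}$ is nonzero, rows $i$ and $i'$ agree on $\Lambda$. They then agree on $M\Lambda$, and in particular $\delta_i=\delta_{i'}$. Thus $\Lambda$ does not meet $U_\delta$, contrary to the hypothesis. Hence $\Lambda'=Y$.
\end{proof}

\subsection{Inversion}
Let $L=(V,\rho)$ be a simple perverse sheaf on $Y$, and let $\eta$ be the generic point of $V$. The birational transformations of $Y$ that are local isomorphisms at $\eta$ and fix $\eta$ form a group, which acts on $\Omega(V)$. Let $\Gamma(L)$ be the subgroup of those $g$ for which $g^*\rho\cong\rho$. If $g\in\Gamma(L)$ is an automorphism of an open set $O$ containing $\eta$, then $g^*(L|_O)\cong L|_O$ by (F2).

\begin{proof}[Proof of Theorem~\ref{thm:rigid} in case \textup{(Inv)}]
Now $S$ is an involution of $Y^\times$, and $L\rightsquigarrow L'$ means that $L'=S_*L$ on $Y^\times$. It suffices to show that $L_1=(V,\rho)$ is constant on $Y$. Put $\Gamma=\Gamma(L_1)$.

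\emph{Step 1: M\"obius transformations.} As $L_1$ is invariant, $\Gamma$ contains the maps that apply $\xi\mapsto\xi+u$ to all entries of one column. As $L_0$ is invariant and $\Gamma=S\Gamma(L_0)S$, it also contains those that apply $\xi\mapsto\xi/(1+u\xi)$ to one column. These generate a copy of $\mathrm{PGL}_2(\Omega)$ for each column. In particular $\Gamma$ contains the inversion $\iota_l$ of column $l$ and the diagonal torus $\Delta\subset\GL_w(\Omega)$. The same argument applies to $A_*L_1$, using $L_2$. So $\Gamma$ also contains $A^{-1}\Delta A$.

\emph{Step 2: linear transformations.} Write $A=M\tau$, where $\tau$ is the translation by $\epsilon=M^{-1}\delta\in Y(\Omega)$. For a scalar $\alpha\in\Omega^\times$, the group $\Gamma$ contains $A^{-1}\alpha A\alpha^{-1}$, which is the translation by $(\alpha-1)\epsilon$. Composing two of these with $\alpha+\alpha'=3$ gives $\tau\in\Gamma$. Hence $M^{-1}\Delta M\subset\Gamma$.

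The group generated by the tori $\Delta$ and $M^{-1}\Delta M$ is a closed subgroup of $\GL_w(\Omega)$ \cite[Prop.~2.2]{Borel}. Its Lie algebra contains the diagonal matrix units $e_{ll}$ and the matrices $M^{-1}e_{ll}M$, whose $(m,m')$ entry is $(M^{-1})_{ml}M_{lm'}$. For given $m\ne m'$ this entry is nonzero for some $l$. The Lie algebra is stable under $\Delta$, and the off-diagonal matrix units have distinct nontrivial weights. So it contains all of them. It follows that $\GL_w(\Omega)\subset\Gamma$.

\emph{Step 3: distinct entries.} Suppose that $x_{il}=x_{i'l}$ on $V$, with $i\ne i'$. Since $V$ is stable under $\GL_w(\Omega)$, rows $i$ and $i'$ agree on $V$. Since $V$ is stable under $\tau$, we get $\epsilon_i=\epsilon_{i'}$, so $\delta_i=\delta_{i'}$. This is impossible, because $V$ meets $U_\delta$. The $T$-stability of $V$ also excludes $x_{il}=0$ and, for odd $p$, $x_{il}=-x_{i'l}$. Thus the squares of the entries of any column are distinct and nonzero at the generic point of $V$.

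\emph{Step 4: a nonlinear symmetry.} For a rational function $f$, let $u_f$ replace $x_{i1}$ by $x_{i1}+f(x_{i2})$ in every row. By Steps 1 and 2, $\Gamma$ contains $u_x$, $u_{-x}$ and $u_{-1/x}=\iota_2u_{-x}\iota_2$. On a row whose first two entries are $\xi$ and $y$, the element $u_x\iota_1u_{-1/x}\iota_1u_x$ acts by
\[
\xi\longmapsto y+\Big(\frac1{\xi+y}-\frac1y\Big)^{-1}=-\frac{y^2}{\xi};
\]
this is Hua's identity. Precomposing with $\xi\mapsto-1/\xi$, we find that $\Gamma$ contains the map $g$ that replaces $x_{i1}$ by $x_{i2}^2x_{i1}$ in every row.

\emph{Step 5: constancy.} In the space of the last $w-1$ columns, let $B$ be the open set where the $x_{i2}^2$ are distinct and nonzero. By Step 3, $O=\Aff^t\times B$ meets $V$. The map $g$ is a fibrewise linear automorphism of $O$, and it preserves $L_1|_O$. This complex is constant along $\mathbf 1=(1,\dots,1)$. By Lemma~\ref{lem:directions}(i), it is constant along
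\[
g^m\mathbf 1=(x_{12}^{2m},\dots,x_{t2}^{2m})\qquad(0\le m<t).
\]
These vectors have an invertible Vandermonde matrix at each point of $B$. By Lemma~\ref{lem:directions}(ii), $L_1|_O$ is pulled back from $B$. By (F2) and (F3), $L_1$ is then pulled back from the space of the last $w-1$ columns.

Steps 4 and 5 apply with any two distinct columns in place of the first two. Hence $L_1$ is constant along every coordinate vector of $Y$, and Lemma~\ref{lem:directions}(ii) shows that it is constant.
\end{proof}

\section{The joint law of the ciphertexts}\label{sec:law}

Fix the data of Theorem~\ref{thmC}. Let $U\subseteq Y$ be the open set, defined over $\Fq$, on which rows $i\ne i'$ differ whenever $k_i=k_{i'}$. In the ideal cipher, the matrix of the $t$ ciphertexts is uniform on $U(\Fq)$. Let $\mu_j$ be the law on $U(\Fq)$, for uniform $c$, of the matrix formed by the $t$ states $z_j$ of \eqref{eq:cipher}. We must compare $\mu_r$ with the uniform law.

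Put $A_j(x)_i=M_jx_i+\kappa_j(k_i)$. Since $\kappa_j$ is injective, $U$ is the set $U_\delta$ attached to $A_j$ in Section~\ref{sec:rigid}. This is the only property of the key schedule that we use.

\subsection{A round as a functor}
Let $\mathcal C\subset\Aff^2$ be defined by $y=x^d$ in case (Pow), and by
\[
x(xy-1)=y(xy-1)=0
\]
in case (Inv). Over any extension of $\Fq$, its points form the graph of $x^d$, respectively of inversion extended by $0\mapsto0$. Let
\[
Z=\{(x,y)\in Y\times U:(x_{il},y_{il})\in\mathcal C\text{ for all }i,l\}.
\]
Equal rows of $x$ give equal rows of $y$, so $x\in U$ for $(x,y)\in Z$. The projections $\pr_1,\pr_2\colon Z\to U$ are quasi-finite. They are bijective on $\Fq$-points, because $s$ permutes $\Fq$. Define
\[
\Phi_j=\Av\circ A_{j*}\circ\pr_{2!}\circ\pr_1^* .
\]
By (F1), (F4) and Lemma~\ref{lem:av}, this functor preserves $\pD^{\le m}(U)$ and complexes of weights $\le0$. By the trace formula, it acts on trace functions as the transition operator of round $j$. That operator is linear, takes $\mu_{j-1}$ to $\mu_j$, fixes constant functions, and does not increase the supremum norm.

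Let $K_0$ be the constant sheaf on the $T$-orbit of the matrix with rows $x_i+\kappa_0(k_i)$, shifted and twisted by $[2w](w)$. It is invariant, has weights $\le0$, lies in $\pD^{\le0}(U)$, and has trace function $\mu_0$.

\begin{proposition}\label{prop:drop}
Let $K\in\pD^{\le m}(U)$ be invariant. Then every constituent of $\pH^m(\Phi_{j+1}\Phi_jK)$ is the constant perverse sheaf $\Ql[n]$ on $U$.
\end{proposition}

\begin{proof}
We may assume that $m=0$ and work over $\Omega$. We identify simple perverse sheaves on $U$ with their intermediate extensions to $Y$.

By Lemma~\ref{lem:av}, every constituent of $\pH^0(\Phi_jK)$ has the form $A_{j*}L_1$, where $L_1$ is an invariant constituent of $\pH^0(\pr_{2!}\pr_1^*K)$. The support of $L_1$ meets $U^\times=U\cap Y^\times$. The map $\pr_1$ identifies $\pr_2^{-1}(U^\times)$ with the open subset $S^{-1}(U^\times)$ of $U^\times$, and $\pr_2$ then becomes the finite map $S$. So $K\mapsto(\pr_{2!}\pr_1^*K)|_{U^\times}$ is t-exact. Therefore $L_1|_{U^\times}$ is a constituent of $S_*(L_0|_{Y^\times})|_{U^\times}$ for some constituent $L_0$ of $\pH^0(K)$. This $L_0$ is invariant, and $L_0\rightsquigarrow L_1$ by (F2).

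Apply the same reasoning to $\Phi_{j+1}$ and the invariant complex $\Phi_jK$. Every constituent of $\pH^0(\Phi_{j+1}\Phi_jK)$ is then of the form $A_{j+1*}L_2$, where
\[
L_0\rightsquigarrow L_1,\qquad A_{j*}L_1\rightsquigarrow L_2,
\]
and the support of $L_1$ meets $U$. By Theorem~\ref{thm:rigid}, $L_2$ is constant on $Y$.
\end{proof}

\subsection{Betti numbers}
For a complex $K$ on $U$ put
\[
\beta(K)=\max_{y\in U(\Omega)}\sum_i\dim\mathcal H^i(K)_y .
\]
In a distinguished triangle, the value of $\beta$ at any vertex is at most the sum of its values at the other two. Put $\Theta_i=\Phi_{2i}\Phi_{2i-1}$, and
\[
H=3(d+2)^{4n+2w}\ \text{ in case (Pow)},\qquad H=3(d+2)^{6n+2w}\ \text{ in case (Inv)}.
\]

\begin{lemma}\label{lem:betti}
Let $0\le h<i\le\lfloor r/2\rfloor$, and let $K$ be $K_0$ or the constant sheaf $\Ql$ on $U$. Then $\beta(\Theta_i\cdots\Theta_{h+1}K)\le H^{i-h}$.
\end{lemma}

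\begin{proof}
Put $m=2(i-h)$. By base change, the stalk at $z_m\in U(\Omega)$ is, up to shift and twist, the compactly supported cohomology of the variety of all
\[
(z_0,\dots,z_{m-1},u_1,\dots,u_m)\in U^m\times T^m
\]
such that corresponding entries of $z_{j-1}$ and $A_{2h+j}^{-1}(z_j-u_j)$ form a point of $\mathcal C$, for $1\le j\le m$. For $K=K_0$, the matrix $z_0$ is restricted to a $T$-orbit, which is an affine subspace of $Y$.

We may replace $U^m$ by $Y^m$, since $z_j\in U$ forces $z_{j-1}\in U$. The variety is thus closed in an affine space of dimension at most $m(n+w)$. It is defined by $mn$ equations in case (Pow) and $2mn$ in case (Inv), all of degree at most $d$. Now apply (F5).
\end{proof}

\subsection{Truncation}
\begin{proof}[Proof of Theorem~\ref{thmC}]
For $1\le i\le\lfloor r/2\rfloor$ define
\[
K_i={}^{\mathrm p}\tau_{\le-i}\,\Theta_iK_{i-1}.
\]
By induction, $K_i$ is invariant, has weights $\le0$ and lies in $\pD^{\le-i}(U)$. Proposition~\ref{prop:drop} gives a distinguished triangle
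\begin{equation}\label{eq:triangle}
K_i\longrightarrow\Theta_iK_{i-1}\longrightarrow\mathcal E_i[n+i-1]\longrightarrow,
\end{equation}
where $\mathcal E_i$ is a lisse sheaf on $U$ that is, over $\Omega$, a successive extension of constant sheaves.

\emph{Step 1: the trace function.} The variety $U$ is geometrically connected, and its geometric fundamental group acts unipotently on $\mathcal E_i$. Taking invariants repeatedly gives a filtration defined over $\Fq$ with geometrically constant quotients. Hence $t_{\mathcal E_i}$ is constant on $U(\Fq)$. The transition operators fix constants, so \eqref{eq:triangle} and induction show that
\begin{equation}\label{eq:constant}
\mu_{2i}-t_{K_i}\quad\text{is constant on }U(\Fq).
\end{equation}

\emph{Step 2: the size of the stalks.} Put $b_i=\beta(\Theta_iK_{i-1})$. On a dense open set, $\mathcal E_i$ is the ordinary cohomology sheaf $\mathcal H^{1-i-n}(\Theta_iK_{i-1})$. So its rank is at most $b_i$. For $1\le h<i$, apply $\Theta_i\cdots\Theta_{h+1}$ to the $h$-th triangle \eqref{eq:triangle}, and filter $\mathcal E_h$ over $\Omega$ by constant sheaves of rank one. Lemma~\ref{lem:betti} gives
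\[
\beta(\Theta_i\cdots\Theta_{h+1}K_h)\le\beta(\Theta_i\cdots\Theta_hK_{h-1})+b_hH^{i-h}.
\]
Summing over $h$ and using Lemma~\ref{lem:betti} for $K_0$, we obtain
\[
b_i\le H^i+\sum_{h=1}^{i-1}b_hH^{i-h}.
\]
By induction $b_i\le2^{i-1}H^i$. Then \eqref{eq:triangle} gives $\beta(K_i)\le2b_i\le(2H)^i$.

\emph{Step 3: weights.} By (F1), the stalks of $K_i$ vanish in degrees greater than $-i$. By (F4) and Step 2,
\[
|t_{K_i}(y)|\le(2H)^iq^{-i/2}\qquad(y\in U(\Fq)).
\]
By \eqref{eq:constant}, the functions $\mu_{2i}$ and $t_{K_i}$ have the same deviation from their means. Therefore
\[
\Big|\mu_{2i}(y)-\frac1{\#U(\Fq)}\Big|\le2(2H)^iq^{-i/2}\le\Big(\frac{4H}{\sqrt q}\Big)^i .
\]
Take $i=\lfloor r/2\rfloor$. If $r$ is odd, the last round does not increase the maximum of the left-hand side. Finally $4H\le12(d+2)^{8n}\le(d+2)^{10n}$, and $4H=12(d+2)^{(4t+2)w}$ in case (Pow).
\end{proof}

\section{Moments}\label{sec:moments}

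Consider the indicator functions of the events ``the permutation with key $k$ sends $x$ to $y$''. A \emph{statistic of degree at most $t$ and size at most $\Sigma$} is a linear combination of products of at most $t$ such indicators, with coefficients whose absolute values sum to at most $\Sigma$. Under multiplication, degrees add and sizes multiply. Thus $W_k(a,b)$ has degree at most $1$, and $D_k(a,b)$ has degree at most $2$; both have size at most $N^2$.

\begin{corollary}\label{cor:transfer}
Suppose that the integer $t\ge1$ satisfies
\begin{equation}\label{eq:admissible}
q\ge(d+2)^{40tw},\qquad r\ge32tw .
\end{equation}
If $X$ is a statistic of degree at most $t$ and size at most $N^{3t}$, then $|\Ex_cX-\Ex_{\id}X|\le N^{-t}$.
\end{corollary}

\begin{proof}
After removing repeated factors, a nonempty product of indicators either vanishes for every family of permutations or is the indicator of an event as in Theorem~\ref{thmC}. By \eqref{eq:admissible}, its two expectations differ by at most $(q^{-1/4})^{16tw}=N^{-4t}$.
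\end{proof}

\subsection{The distribution over the keys}
\begin{proof}[Proof of Theorem~\ref{thmA}]
We treat $p=2$ and odd $p$ separately, so that $G$ and $\lambda$ are fixed. The Gaussian and Poisson laws are determined by their moments. Weak convergence to a nondegenerate Gaussian law is uniform on closed convex sets \cite{Rao}; we use this on $\mathbb R$ if $p=2$, where $W_k$ is real, and on $\mathbb C$ otherwise. On the integers, weak convergence implies convergence in total variation. So there are $m\ge1$ and $\eta>0$, depending only on $\varepsilon$, with the following property. Assertions (i) and (ii) hold for $(a,b)$ provided that, for each of the statistics
\[
g_k=W_k(a,b)^i\,\overline{W_k(a,b)}{}^{\,j}\quad(i+j\le m),\qquad g_k=D_k(a,b)^i\quad(i\le m),
\]
the average $N^{-1}\sum_kg_k$ is within $\eta$ of the corresponding Gaussian or Poisson moment.

Fix one of these statistics, and put $\gamma=\Ex_{\id}\,g_k$, which does not depend on $k$. By Lemma~\ref{lem:random}(iii), $\gamma$ is within $\eta/2$ of the desired moment once $q$ is large. Put
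\[
X=\frac1N\sum_k(g_k-\gamma),
\]
and fix an integer $h>\nu+2$. In the ideal cipher the summands are independent and centred, and their moments of order at most $2h$ are $O_{m,h}(1)$ by Lemma~\ref{lem:random}. In the expansion of $|X|^{2h}$, only terms in which no key occurs exactly once can have nonzero expectation. There are $O_h(N^h)$ of them, so
\[
\Ex_{\id}|X|^{2h}=O_{m,h}(N^{-h}).
\]

The statistic $X$ has degree at most $2m$ and size at most $2N^{2m}$. Hence $|X|^{2h}$ has degree at most $t=4mh$ and size at most $N^{3t}$. This $t$ depends only on $\varepsilon$ and $\nu$, so \eqref{eq:admissible} holds if $r_0$ is large. Corollary~\ref{cor:transfer} and Markov's inequality give
\[
{\Pr}_c\big(|X|>\eta/2\big)=O_{m,h,\eta}(N^{-h}).
\]
There are $O_m(N^2)$ choices of $a$, $b$ and the statistic. As $h>\nu+2$, the total exceptional proportion is at most $N^{-\nu}$ for large $q$.
\end{proof}

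\subsection{Bounds for every key}
\begin{proof}[Proof of Theorem~\ref{thmB}]
Since $r\ge\theta\log q$, there is $c_1=c_1(d,w,\theta)>0$ such that \eqref{eq:admissible} holds for all $1\le t\le c_1\log N$. Fix $k$, $a$ and $b$, and assume that $q$ is large.

Let $h=\lfloor\frac12c_1\log N\rfloor$. Lemma~\ref{lem:random}(i) and Corollary~\ref{cor:transfer}, with $t=2h$, give
\[
\Ex_c|W_k(a,b)|^{2h}\le(C_0h)^h+1\le(2C_0h)^h .
\]
So $|W_k(a,b)|^2>2C_0C_1h$ with probability at most $C_1^{-h}$. This is at most $N^{-\nu-4}$ for a suitable constant $C_1=C_1(c_1,\nu)$.

Next let $m=\lceil(\nu+5)\log N/\log\log N\rceil$, so that $2m\le c_1\log N$. The number $X_m$ of sets of $m$ disjoint right pairs for the key $k$ is a statistic of degree at most $2m$ and size at most $N^{2m}$. A right pair meets at most two others, so $D_k(a,b)\ge3m$ implies $X_m\ge1$. Lemma~\ref{lem:random}(ii), Corollary~\ref{cor:transfer} and Stirling's formula give
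\[
{\Pr}_c\big(D_k(a,b)\ge3m\big)\le\frac{4^m}{m!}+N^{-2m}\le N^{-\nu-4}.
\]
There are fewer than $N^3$ triples $(k,a,b)$. Summing the two bounds over them gives an exceptional proportion at most $2N^{-\nu-1}\le N^{-\nu}$.
\end{proof}

\end{document}
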